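\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title[Reflectionless Measures for Riesz Transforms]
{Reflectionless Measures for Riesz Transforms:\\ Rigidity of Cycles in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $1\le n<d$. Jaye and Nazarov, and more recently Tolsa, have asked whether a measure on
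$\R^d$ with $n$-dimensional growth, whose $n$-dimensional Riesz transform is constant on its
support, must be a multiple of Lebesgue measure on an $n$-plane. We prove that it must, for
all $n$ and $d$, under one topological side condition: the support contains a rectifiable
$n$-cycle of positive measure. This settles the question when the support is an entire
Lipschitz graph of any slope, and, for Ahlfors--David regular measures, when it is a
topological manifold without boundary. There is no hypothesis of smallness, and none at
infinity. The proof uses the sign of the divergence of the Riesz kernel on $(n+1)$-planes as a
bound on Morse indices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is the class of measures whose Riesz transform is constant on their own support.
Take integers $1\le n<d$, the kernel $K(x)=x/|x|^{n+1}$, and a non-negative Borel measure
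$\mu$ on $\R^d$ with
\begin{equation}\label{e:growth}
\mu(B(x,r))\le C_0r^n,\qquad x\in\R^d,\ r>0.
\end{equation}
Write $B_R=B(0,R)$. Following Jaye and Nazarov \cite{JN1,JN2}, call $\mu$
\emph{reflectionless} if
\begin{equation}\label{e:refl}
\lim_{R\to\infty}\iint_{B_R\times B_R}K(x-y)\,(\psi(x)-\psi(y))\;\mu(dx)\,\mu(dy)=0
\end{equation}
for all compactly supported Lipschitz $\psi$ with $\int\psi\,d\mu=0$. The evident examples are
the \emph{flat} measures $\theta\,\Hn|_L$, where $\theta>0$ and $L$ is an affine $n$-plane.

Are there other nonzero examples? This is Question 1.2(b) of \cite{JN2} for Ahlfors--David
regular measures, and Question 4.10 of Tolsa's survey \cite{T26} in general. The survey
records the classification for $n=1$, see also \cite{JN0}, and lists the cases
$2\le n\le d-1$ as open.

We answer the question for measures that live, at least in part, on a surface without
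boundary. By an \emph{$n$-cycle} we mean a locally rectifiable $n$-chain modulo a prime $p$,
with zero boundary. Such a chain is an oriented $n$-rectifiable Borel set $M$ of locally finite
measure, its \emph{carrier}, with multiplicities in $\mathbb Z_p\setminus\{0\}$. Say that $\mu$
\emph{charges a cycle} if the carrier of some $n$-cycle satisfies
\begin{equation}\label{e:charge}
M\subset\supp\mu,\qquad \mu(M)>0.
\end{equation}
Nothing is asked of the rest of the support.

\begin{theorem}\label{t:main}
Let $1\le n<d$, and let $\mu$ be a reflectionless measure on $\R^d$ satisfying
\eqref{e:growth}. Then $\mu$ is flat if and only if it charges a cycle.
\end{theorem}

The side condition can be read off from the topology of the support. Recall that $\mu$ is
Ahlfors--David regular if \eqref{e:growth} can be reversed, with another constant, for
$x\in\supp\mu$ and $r$ at most the diameter of the support.

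\begin{proposition}\label{p:cycle}
A measure with \eqref{e:growth} charges a cycle in each of these cases.
\begin{enumerate}
\item Its support contains a closed set $M$, with $\mu(M)>0$, which is an $n$-dimensional
Lipschitz submanifold without boundary.
\item It is Ahlfors--David regular, and its support contains a closed set $\Sigma$ with
$\widetilde H_{d-n-1}(\R^d\setminus\Sigma;\mathbb Z_p)\ne0$ for some prime $p$. One can take for
$\Sigma$ any closed subset that is a topological $n$-manifold without boundary.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{c:graph}
A reflectionless measure with \eqref{e:growth}, whose support is the graph of a locally
Lipschitz map $\R^n\to\R^{d-n}$, is flat. An Ahlfors--David regular reflectionless measure is
flat if and only if $\widetilde H_{d-n-1}(\R^d\setminus\supp\mu;\mathbb Z_2)\neq0$.
\end{corollary}

The first assertion is a Bernstein theorem in every codimension. Its analogue for minimal
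graphs is false even under a global Lipschitz bound \cite{LO}. We do not settle the question
for measures that charge no cycle. Surfaces with boundary and sets of Cantor type, for
instance, are not excluded as supports by anything below.

The closest earlier work is that of Chen, Liu and Liu \cite{CLL}. They prove flatness for
measures which are flat outside a compact set, and for Lipschitz graphs of finite
$\dot H^{1/2}$ energy whose density is bounded above and below and differs from a constant by
an $L^2$ function. In both cases the hypotheses make the measure asymptotic to a plane. The main
task here is to produce such a plane. Lemma~\ref{l:local}, which takes over from that point,
contains both of their results. A full answer for regular measures would imply a positive
solution of the David--Semmes problem \cite{JN2}. That problem was solved in codimension one in
\cite{NTV}, and a solution in the remaining codimensions is presented in the preprint
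\cite{OAI}. Its conclusion, uniform rectifiability, places no restriction on a Lipschitz graph.
We use neither paper, nor any $L^2$ bound for the Riesz transform.

The idea that drives the proof is taken from the energy lemma of Lacey and Wick \cite{LW}.
The derivative of a Riesz transform is a symmetric tensor whose trace has a sign, and so it is
nondegenerate on measures that spread out in enough directions. Their weights must be of full
dimension, which ours are far from being. We therefore take the divergence along an
$(n+1)$-dimensional subspace $\Pi$:
\begin{equation}\label{e:div}
\operatorname{div}_\Pi\frac{X}{|X|^{n+1}}=(n+1)\frac{\dist(X,\Pi)^2}{|X|^{n+3}}\ge0.
\end{equation}
The sign survives. And the degenerate case, concentration near a plane, which is ruled out by
hypothesis in \cite{LW}, is now the conclusion we want.

The argument has these elements.
(1) The Riesz transform is the gradient of a Lipschitz potential $V$, which we extend to one
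more variable $t$. The facts about $V$ in \S\ref{s:pot} are versions of the Cotlar lemma, the
collapse lemma and the extremal argument of \cite{JN1,JN2}. We prove them in the form needed.
(2) By \eqref{e:div}, $V$ is $(n+1)$-plurisubharmonic, as observed by Harvey and Lawson
\cite{HL}. Traces of this kind also appear in the study of principal values \cite{RT,T08}.
Such functions have Morse index at most $n$, so $n$-cycles bound inside their sublevel sets.
This mechanism goes back to Andreotti and Frankel \cite{AF}, and in the real setting to Sha
\cite{Sha} and Wu \cite{Wu}.
(3) The new step is to tilt $V$ in the extra variable, by a slope that grows slowly from small
to large. A cylinder over the given cycle then produces a cycle that does \emph{not} bound in a
sublevel set. So \eqref{e:div} is nearly degenerate at some critical point, and the tilt
forces $\mu$ to have mass below that point. See Lemma~\ref{l:energy}. In codimension one, a
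conclusion of this type would come from the Friedland--Hayman inequality \cite{FH}.
(4) Flatness is carried from large scales to all scales by linearization, in the manner of De
Giorgi and Allard \cite{All}. We claim no novelty for this scheme. Compare
\cite{T08,NTV,CLL,OAI} for the analysis of Riesz transforms of nearly flat measures.

\section{Conventions}

\begin{itemize}
\item We normalize $C_0=1$, and let $\mathcal R$ be the class of nonzero reflectionless
measures with this growth. Balls are open. Implied constants depend on $n$ and $d$, unless we
say otherwise.

\item We identify $\R^d$ with $\R^d\times\{0\}\subset\R^{d+1}$. Points of $\R^{d+1}$ are
$X=(x,t)$, and $e=(0,1)$. The kernel $K$ is defined on $\R^{d+1}$ by the same formula. It is the
gradient of $k(X)=-|X|^{1-n}/(n-1)$, or of $k(X)=\log|X|$ if $n=1$. For $x\in\R^d$, set
$K_r(x)=x/(|x|^2+r^2)^{(n+1)/2}$.

\item A subspace $\Pi$ is identified with the orthogonal projection onto it, and $\tr_\Pi$ is
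the trace of a quadratic form restricted to $\Pi$.

\item These consequences of \eqref{e:growth} are used without comment. For $r>0$ and Borel
sets $U$,
\begin{gather*}
\int_{B(x,r)}\frac{\mu(dy)}{|x-y|^{n-1}}\lesssim r,\qquad
\int_{U}\frac{\mu(dy)}{|x-y|^{n-1}}\lesssim\mu(U)^{1/n},\\
\int\frac{\mu(dy)}{(r+|x-y|)^{n+1}}\lesssim\frac1r .
\end{gather*}
\end{itemize}

\subsection{Chains}
Chains are locally rectifiable and taken modulo $p$. We need three standard facts, for which
see \cite[4.2.26, 4.3, 4.4]{Fed} and \cite{Fle}.

\emph{Slicing.} Let $T$ be a cycle with carrier $M$, and $g$ a Lipschitz function. For almost
every $c$, the boundary of $T|_{\{g<c\}}$ is a chain carried by $M\cap\{g=c\}$. The slice of a
chain by almost every fiber of an orthogonal projection is carried by the intersection of the
fiber with the carrier, with the same multiplicities up to sign. Slicing commutes with the
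boundary, up to sign.

\emph{Homology.} In an open set, compactly supported cycles modulo boundaries of compactly
supported chains give singular homology with coefficients in $\mathbb Z_p$.

\emph{Compactness.} A sequence of $n$-cycles with locally bounded masses has a subsequence
which converges, locally in the flat norm, to an $n$-cycle.

\section{The Potential}\label{s:pot}

In this section $d=n$ is allowed. For $\mu$ with \eqref{e:growth} and $b\in\R^d$, set
\begin{equation}\label{e:V}
V(X)=\int\bigl[k(X-y)-k(e-y)-K_1(-y)\cdot x\bigr]\,\mu(dy)-b\cdot x+\text{const}.
\end{equation}
The integrand is $O(|y|^{-n-1})$ at infinity. Thus $V$ is continuous, even in $t$, and smooth
off $\supp\mu$. For $t>0$,
\begin{equation}\label{e:DV}
\partial_tV(X)=\int\frac{t\,\mu(dy)}{|X-y|^{n+1}},\qquad D^2V(X)=\int DK(X-y)\,\mu(dy).
\end{equation}
Conversely, a continuous function, even in $t$, with \eqref{e:DV} has the form \eqref{e:V}.
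There is a constant $\Lambda=\Lambda(n)$, fixed from now on, so that
\begin{equation}\label{e:Lambda}
0\le\partial_tV\le\Lambda,\qquad |D^2V|\lesssim 1/t,\qquad t>0.
\end{equation}

\begin{lemma}[Potential]\label{l:pot}
A nonzero $\mu$ with \eqref{e:growth} is reflectionless if and only if there is a choice of
$b$ for which
\begin{equation}\label{e:zero}
\Bigl|\int\psi(x)\,\nabla_xV(x,r)\,\mu(dx)\Bigr|\lesssim r\Lip(\psi)\,\mu(\supp\psi)
\end{equation}
for all $r>0$ and compactly supported Lipschitz $\psi$. In that case $b$ is unique, and
$\Lip(V)\lesssim1$.
\end{lemma}

We call this $V$ \emph{the potential} of $\mu$. By \eqref{e:DV} and \eqref{e:zero}, the class
$\mathcal R$ is preserved by isometries, and $r^{-n}\mu(z+r\,\cdot)\in\mathcal R$ has potential
$r^{-1}(V(z+r\,\cdot)-V(z))$.

\begin{proof}
Denote the integral in \eqref{e:zero} by $I_r(\psi)$. For large $R$, with
$b_R=\int_{B_R}K_1(-y)\,\mu(dy)$,
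\begin{multline}\label{e:I}
I_r(\psi)=\frac12\iint_{B_R\times B_R}K_r(x-y)(\psi(x)-\psi(y))\,\mu(dx)\mu(dy)\\
+\int\psi(x)\int_{B_R^c}[K_r(x-y)-K_1(-y)]\,\mu(dy)\mu(dx)-(b+b_R)\int\psi\,d\mu.
\end{multline}
This has a limit $I_0(\psi)$ as $r\to0$, and the middle term is $O(1/R)$. So \eqref{e:refl}
says that $I_0$ vanishes on functions of mean zero. Equivalently, $I_0\equiv0$ for exactly one
$b$. Certainly \eqref{e:zero} implies $I_0\equiv0$. If $I_0\equiv0$, then
\[
I_r(\psi)=\frac12\iint(K_r-K)(x-y)\,(\psi(x)-\psi(y))\,\mu(dx)\mu(dy),
\]
and \eqref{e:zero} follows from $|z|\,|K_r(z)-K(z)|\lesssim\min\{|z|^{1-n},r^2|z|^{-n-1}\}$.

It remains to bound $\nabla_xV(x,t)$ for $t>0$. Let $r$ be the least of the numbers $2^jt$,
$j\ge0$, with
\[
0<\mu(B(x,2r))\le2^{n+1/2}\mu(B(x,r)).
\]
It exists by \eqref{e:growth}. Apply \eqref{e:zero} to a non-negative bump which is one on
$B(x,r)$ and is supported in $B(x,2r)$. By \eqref{e:Lambda}, $\nabla_xV(\cdot,r)$ has bounded
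oscillation on that ball, and hence $|\nabla_xV(x,r)|\lesssim1$. For $t\le s\le r$, minimality
gives $\mu(B(x,s))\lesssim s^n(s/r)^{1/2}$, so that $|D^2V(x,s)|\lesssim(sr)^{-1/2}$.
Integrate this from $t$ to $r$.
\end{proof}

\subsection{Limits}

\begin{lemma}[Limits]\label{l:limit}
Let $\mu_j\in\mathcal R$ converge weakly to $\nu$, and normalize the potentials by $V_j(0)=0$.
Along a subsequence, $V_j$ converges locally uniformly to a function $W$, and the following hold.
\begin{enumerate}
\item If $\nu\ne0$, then $\nu\in\mathcal R$ and $W$ is its potential. If $\nu=0$, then $W$ is a
linear function of $x$.
\item If $\nu=\theta\Hn|_L$ is flat, then $W=c_n\theta\dist(\cdot,L)+\textup{const}$, with $c_n>0$.
\item \textup{(Collapse)} If $x_0\in\R^d\setminus\supp\nu$ and $\nabla_xW(x_0)\ne0$, then some
ball about $x_0$ is $\mu_j$-null for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
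The $V_j$ are uniformly Lipschitz, with derivatives of all orders locally bounded in $t>0$.
Both \eqref{e:DV} and \eqref{e:zero} pass to the limit, which proves (1). For (2), the
principal value of $\int_LK(X-y)\,\Hn(dy)$ is $c_n\nabla\dist(X,L)$, and this vector is vertical
when $x\in L$.

For (3), rescale so that $x_0=0$, $\nu(B_2)=0$, and $\xi\cdot\nabla_xW\ge3\tau$ on $B_1$, for a
unit vector $\xi$ and some $\tau>0$. Since $\mu_j(B_1)\to0$, the functions
$V_j^{\mathrm{out}}=V_j-k*(\mu_j|_{B_1})$ also converge locally uniformly to $W$. Their second
derivatives are locally bounded in $B_1$. Hence $\xi\cdot\nabla_xV_j^{\mathrm{out}}\ge2\tau$ on
$B_{3/4}$ for large $j$.

For $i\ge0$, let $U_i$ be the ball about $0$ of radius $\frac12+2^{-i-1}$, and $m_i=\mu_j(U_i)$.
Take $\mathbf 1_{U_{i+2}}\le\psi\le\mathbf 1_{U_{i+1}}$ with $\Lip(\psi)\lesssim2^i$. The
identity $I_0(\psi)=0$ reads
\begin{multline*}
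\int\psi(x)\Bigl[\nabla_xV^{\mathrm{out}}_j(x)+\int_{U_0\setminus U_i}K(x-y)\,\mu_j(dy)\Bigr]\mu_j(dx)\\
=-\frac12\iint_{U_i\times U_i}K(x-y)(\psi(x)-\psi(y))\,\mu_j(dx)\mu_j(dy).
\end{multline*}
The inner integral on the left is at most $C\sum_{l<i}2^{ln}m_l$, and the right side is at most
$C2^im_i^{1+1/n}$. Fix $\gamma>0$, small in terms of $\tau$. We claim that
$m_l\le\gamma2^{-(n+1)l}$ for all $l$. For large $j$ this is so for $l=0,1$. If it is so for
$l\le i$, the inner integral is at most $\tau$, and
$\tau m_{i+2}\le C\gamma^{1/n}m_i$. This gives the claim for $l=i+2$. Therefore
$\mu_j(B_{1/2})=0$.
\end{proof}

We draw two consequences.

\begin{lemma}\label{l:plane}
If $\mu\in\mathcal R$ is supported in an $n$-plane, then $\mu$ is flat.
\end{lemma}

\begin{proof}
We can take $d=n$, so that $V$ is harmonic in $\Omega=\R^{n+1}\setminus\supp\mu$. Suppose that
$m=\sup_\Omega\partial_\xi V$ is positive for a unit vector $\xi\in\R^n$, and take
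$X_j\in\Omega$ with $\partial_\xi V(X_j)\to m$. Translate and dilate so that the origin is a
nearest point of the support to $X_j$, and $|X_j|=1$. Pass to a subsequence with $X_j\to X$,
and with limits $\nu$ and $W$ as in Lemma~\ref{l:limit}. The function $\partial_\xi W$ is
harmonic in $\{t\neq0\}\cup B(X,1)$, even in $t$, and attains its maximum $m$ at $X$. So it
equals $m$ there. If $\nu\neq0$, this contradicts \eqref{e:zero} as $r\to0$. If $\nu=0$, the
collapse property contradicts the fact that the origin is in all the supports.

Thus $V$ depends only on $t$, and is affine for $t>0$. By \eqref{e:DV}, the Poisson integral of
$\mu$ is constant.
\end{proof}

\begin{lemma}\label{l:tangent}
Let $\mu\in\mathcal R$, and let $M\subset\supp\mu$ be an $n$-rectifiable Borel set of locally
finite measure. Write $\mu|_M=f\,\Hn|_M$. At $\Hn$-almost every $z\in M$, with $L_z$ the
approximate tangent space,
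\[
V(z+X)=V(z)+c_nf(z)\dist(X,L_z)+o(|X|).
\]
\end{lemma}

\begin{proof}
The density $f$ exists by \eqref{e:growth}. At almost every $z\in M$, the measure
$\mu|_{M^c}$ has zero $n$-density, and $r^{-n}\mu(z+r\,\cdot)\to f(z)\Hn|_{L_z}$ as $r\to0$. If
$f(z)>0$, use Lemma~\ref{l:limit}(2). If $f(z)=0$, each limit $W$ is linear in $x$, and it
vanishes by the collapse property, since $z\in\supp\mu$.
\end{proof}

\section{The Energy Inequality}

The energy of \cite{LW} is the mean square distance to a point. The one that goes with
\eqref{e:div} is the mean square distance to a plane, that is, the Jones number
\[
E(r)^2=\inf_L\frac1{r^n}\int_{B_r}\frac{\dist(y,L)^2}{r^2}\,\mu(dy),
\]
where $L$ runs over affine $n$-planes.

\begin{definition}\label{d:infty}
The measure $\mu$ is \emph{flat at infinity} if
\begin{equation}\label{e:mass}
\liminf_{r\to\infty}r^{-n}\mu(B_r)>0,
\end{equation}
and for each $\epsilon>0$ there is an $R_*>1/\epsilon$ with
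\begin{equation}\label{e:E}
E(r)^2\le\epsilon\,r/R_*,\qquad r\ge R_*.
\end{equation}
\end{definition}

A flat measure charges the cycle given by its plane. The other direction of
Theorem~\ref{t:main} is the combination of the next two lemmas.

\begin{lemma}[A Cycle implies Small Energy]\label{l:energy}
If $\mu\in\mathcal R$ charges a cycle, then it is flat at infinity.
\end{lemma}

\begin{lemma}[Global to Local]\label{l:local}
If $\mu\in\mathcal R$ is flat at infinity, then it is flat.
\end{lemma}

The second makes no use of the side condition, and is proved in \S\ref{s:local}. The first
rests on two topological facts that work against each other.

\subsection{Index and Linking}

\begin{lemma}[Index]\label{l:index}
Let $\Phi$ be smooth on $\R^{d+1}$, with $\nabla\Phi(X)\cdot X/|X|\to\infty$ as $|X|\to\infty$.
Suppose that $\tr_\Pi D^2\Phi>0$ at every critical point, for every $(n+1)$-dimensional
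subspace $\Pi$. Then, for each $c$, every compactly supported $n$-cycle in $\{\Phi<c\}$ bounds
a compactly supported chain in $\{\Phi<c\}$.
\end{lemma}

\begin{proof}
Let $Z$ be the cycle, and $\Phi_\xi(X)=\Phi(X)-\xi\cdot X$. For $|\xi|\le1$, the critical points
of $\Phi_\xi$ and the sets $\{\Phi_\xi\le c\}$ lie in a fixed ball. So for small $\xi$ the
hypothesis holds for $\Phi_\xi$ as well, and there is a regular value $c'$ with
\[
\supp Z\subset\{\Phi_\xi<c'\}\subset N:=\{\Phi_\xi\le c'\}\subset\{\Phi<c\}.
\]
By Sard's theorem we can assume that $\Phi_\xi$ is a Morse function. It is proper, with
finitely many critical points, each of index at most $n$. Up to homotopy, $\R^{d+1}$ is then
obtained from $N$ by attaching cells of dimension at most $n$ \cite[\S3]{Mil}. Hence
$H_{n+1}(\R^{d+1},N)=0$, and $H_n(N)$ injects into $H_n(\R^{d+1})=0$.
\end{proof}

\begin{lemma}[Linking]\label{l:link}
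Let $\mu\in\mathcal R$ charge a cycle. There are $A,\eta>0$, $c\in\R$, and a compact set
$S\subset\R^{d+1}$, with
\begin{equation}\label{e:S}
V(X)-At>c+\eta,\qquad X\in S,
\end{equation}
and with this property. For almost every large $R'$, there is an $n$-cycle $Z$ in
$\R^{d+1}\setminus S$ that bounds no compactly supported chain there, and every
$X\in\supp Z$ satisfies
\begin{equation}\label{e:Z}
V(x,0)\le c,\qquad t\ge0,\qquad |X|\le2R',\qquad\text{and either $t=0$ or $|X|\ge R'$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $T$ be a cycle whose carrier $M$ satisfies \eqref{e:charge}. By Lemma~\ref{l:tangent}, the
tangential gradient of $V$ vanishes almost everywhere on $M$. The coarea formula gives
$\mathcal H^{n-1}(M\cap\{V=c\})=0$ for almost every $c$. So, by slicing, $T_c=T|_{\{V<c\}}$ is a
cycle for almost every $c$.

As $\mu(M)>0$, we can choose $z\in M$ with $f(z)>0$, at which Lemma~\ref{l:tangent} holds, and
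at which $M$ agrees with a $C^1$ submanifold through $z$ up to a set of density zero. To ease
notation take $z=0$ and $V(0)=0$. Put $L=L_z$ and $\kappa=c_nf(z)$, and let $\pi$ be the
orthogonal projection of $\R^{d+1}$ onto $L$. For $q\in L$ with $|q|\le r$, let $D_q$ be the
closed disc in $\pi^{-1}(q)$ with center $q$ and radius $r$. Fix $r$ so small that
\[
|V(X)-\kappa\dist(X,L)|\le\kappa r/16,\qquad |X|\le2r,
\]
and so that, for $q$ in a set $G$ of positive measure, $D_q$ meets $M$ in exactly one point,
which is within $r/16$ of $q$. The latter is possible because the submanifold has this
property for all $q$, and the exceptional set projects to a set of measure $o(r^n)$. At the
point of intersection, $V\le\kappa r/8$.

Choose $c\in(\kappa r/8,\kappa r/4)$ such that $T_c$ is a cycle. Let $S$ be the union of the
spheres $\partial D_q$, $|q|\le r$. Then \eqref{e:S} holds with $A=\kappa/4$ and
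$\eta=\kappa r/4$. For almost every $R'>2r$, set
\[
Z=\partial\bigl(T_c|_{B_{R'}}\times[0,R']\bigr).
\]
This cycle consists of the bottom, the top and the side of a cylinder, and the side lies over
$\partial B_{R'}$. So \eqref{e:Z} holds, and $\supp Z$ misses $S$.

Suppose that $Z=\partial Y$, with $Y$ compactly supported off $S$. For almost every $q\in G$,
the slice of $Y$ in $\pi^{-1}(q)$ is a $1$-chain that misses $\partial D_q$. The multiplicities
of its boundary points inside $D_q$ therefore add up to zero. But that boundary is the slice of
$Z$, up to sign, and inside $D_q$ it is one point with nonzero multiplicity.
\end{proof}

\subsection{Tilting the Potential}

\begin{proof}[Proof of Lemma~\ref{l:energy}]
Take $A,\eta,c,S$ from Lemma~\ref{l:link}. Implied constants may now depend on $A$. Fix
$0<\rho<\eta/\Lambda$, and set $V_\rho(x,t)=V(x,\sqrt{t^2+\rho^2})$. This function is smooth, and
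$V\le V_\rho\le V+\Lambda\rho$. The divergence identity \eqref{e:div} becomes
\begin{equation}\label{e:trace}
\tr_\Pi D^2V_\rho(X)=(n+1)\int\frac{\dist(y,X+\Pi)^2+\rho^2}{(|X-y|^2+\rho^2)^{(n+3)/2}}\,\mu(dy)>0 .
\end{equation}

Let $0<\epsilon<1$, and let $R$ be any number with $S\subset\{|X|<R\}$. Fix a smooth
nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The
slope of the tilt is
\[
a(X)=A+\Lambda\,\chi\bigl(\epsilon\log(|X|/R)\bigr).
\]
With $\mathcal A$ the annulus $\{R<|X|<R\exp(1/\epsilon)\}$, we have
\begin{equation}\label{e:tilt}
\partial_t(ta)\ge A,\qquad |D^2(ta)|\lesssim\frac{\epsilon}{|X|}\,\mathbf 1_{\mathcal A}.
\end{equation}
Choose $R'>R\exp(1/\epsilon)$ and $Z$ as in Lemma~\ref{l:link}. Let $\Psi\ge0$ be smooth, radial
and convex, vanishing for $|X|\le2R'$, with radial derivative tending to infinity. Define
\[
\Phi(X)=V_\rho(X)-t\,a(X)+\frac A2\bigl(\sqrt{R^2+t^2}-R\bigr)+\Psi(X).
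\]
The first three terms have bounded gradients, and the last two are convex.

On $S$ we have $\Phi\ge V-At>c+\eta$. On $\supp Z$ we have $\Phi\le c+\Lambda\rho<c+\eta$.
This is clear if $t=0$. Otherwise $a=A+\Lambda$ by \eqref{e:Z}, and \eqref{e:Lambda} gives
\[
\Phi\le c+\Lambda(t+\rho)-(A+\Lambda)t+At/2 .
\]
So $Z$ lies in $\{\Phi<c+\eta\}$ and does not bound there. By Lemma~\ref{l:index}, there is a
critical point $X=(x,t)$ of $\Phi$, and an $(n+1)$-dimensional $\Pi$, with
\begin{equation}\label{e:bad}
\tr_\Pi D^2\Phi(X)\le0 .
\end{equation}
In view of \eqref{e:trace} and \eqref{e:tilt}, the point $X$ is in $\mathcal A$, where $\Psi=0$.

We first use the equation $\partial_t\Phi(X)=0$. It gives
\[
\frac A2\le\partial_tV_\rho(X)=\int\frac{t\,\mu(dy)}{(|X-y|^2+\rho^2)^{(n+1)/2}} .
\]
In particular $t>0$. The right side is at most $\Lambda t/\sqrt{t^2+\rho^2}$, so that
$\rho\lesssim t$. The points with $|y-x|\ge\lambda t$ contribute $O(1/\lambda)$ to the integral.
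Hence, for some $\lambda=\lambda(n,A)$,
\begin{equation}\label{e:below}
\mu(B(x,\lambda t))\ge At^n/4 .
\end{equation}

Next we use \eqref{e:bad}. The third term of $\Phi$ has second derivative at least $A/(6R)$
when $t\le R$. Since $\rho\lesssim t\le|X-y|$, we obtain from \eqref{e:trace} and
\eqref{e:tilt} the central estimate
\begin{equation}\label{e:central}
\int\frac{\dist(y,X+\Pi)^2}{|X-y|^{n+3}}\,\mu(dy)+\mathbf 1_{\{t\le R\}}\frac{|\Pi e|^2}{R}
\lesssim\frac\epsilon{|X|}.
\end{equation}
By \eqref{e:below} and \eqref{e:central}, some $y_0\in\R^d$ with $|y_0-x|<\lambda t$ is within
$C\sqrt\epsilon\,t$ of $X+\Pi$. For small $\epsilon$, the vector $\Pi(X-y_0)$ then has last
coordinate at least $t/2$, and length at most $(\lambda+1)t$. Thus $\Pi$ is transverse to $\R^d$:
\begin{equation}\label{e:transverse}
|\Pi e|\ge\sigma:=1/(2\lambda+2).
\end{equation}
Return to \eqref{e:central}, and recall that $|X|>R$. There is an $\epsilon_0>0$, independent
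of $R$, such that for $\epsilon\le\epsilon_0$ we have both \eqref{e:transverse} and $t>R$.

Take $\epsilon=\epsilon_0$. By \eqref{e:below}, the ball about the origin of radius
$(\lambda+1)\exp(1/\epsilon_0)R$ has measure at least $AR^n/4$. This is true for all large $R$,
and \eqref{e:mass} follows.

Now take any $\epsilon\le\epsilon_0$. The set $L=(X+\Pi)\cap\R^d$ is an $n$-plane, and
\[
\dist(y,L)\le(1+1/\sigma)\dist(y,X+\Pi),\qquad y\in\R^d.
\]
Indeed, project $y$ onto $X+\Pi$, and then move parallel to $\Pi e$ until the last coordinate
vanishes. For $r\ge|X|$ and $y\in B_r$ we have $|X-y|\le2r$, so \eqref{e:central} yields
$E(r)^2\lesssim\epsilon r/|X|$. As $\epsilon$ is arbitrarily small and $R$ arbitrarily large,
this is \eqref{e:E}, with $R_*=|X|$.
\end{proof}

\subsection{Measures that Charge a Cycle}

\begin{proof}[Proof of Proposition~\ref{p:cycle}]
In case (1), $M$ with multiplicity one is a cycle modulo $2$, as one checks in bi-Lipschitz
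charts.

In case (2), Alexander duality identifies $\widetilde H_{d-n-1}(\R^d\setminus\Sigma)$ with the
compactly supported \v Cech cohomology $H^n_c(\Sigma)$. For an $n$-manifold without boundary,
and $p=2$, this group is not zero. That proves the last sentence of the Proposition.

Let $\Gamma$ be a polyhedral cycle that represents a nonzero class in
$\widetilde H_{d-n-1}(\R^d\setminus\Sigma)$, and write $\Gamma=\partial D$ with $D$ a polyhedral
chain in $\R^d$. Let $\Sigma_j$ be the union of the closed dyadic cubes of side $2^{-j}$ that
meet $\Sigma$. For some $\delta>0$ and all large $j$, it is at distance more than $\delta$ from
$\Gamma$, and $\Gamma$ does not bound in its complement. Over a field, the locally finite
homology of the complex $\Sigma_j$ is dual to its compactly supported cohomology. So there is a
cycle $T_j$, made of $n$-faces of $\Sigma_j$, whose linking number with $\Gamma$ is one. That
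is, $T_j$ has intersection number one with $D+v$, for almost every $|v|<\delta$.

By regularity of $\mu$, at most $C_R2^{jn}$ of the cubes meet $B_R$. The masses of the $T_j$ are
therefore locally bounded, and a subsequence converges to a cycle $T$ supported in $\Sigma$.
Suppose that $T=0$. In a large ball we would have $T_j=Y_j+\partial Y_j'$, where the masses of
$Y_j$ and $Y'_j$ tend to zero. For large $j$ and most $v$, the chain $D+v$ misses the carrier
of $Y_j$, and $\Gamma+v$ misses that of $Y'_j$. The intersection number is then zero, by
slicing. So $T\neq0$. Finally, $\mu$ is comparable to $\Hn$ on its support, and the carrier of
$T$ satisfies \eqref{e:charge}.
\end{proof}

\subsection{An Example}

In Lemma~\ref{l:link}, the tangential part of \eqref{e:refl} puts a cycle in a sublevel set of
$V$, and the normal part lifts $S$ above that level. The second cannot be dispensed with. Let
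$\mu$ be surface measure on the cone $\{|x'|=|x_4|\}\subset\R^3\times\R$ of Kowalski and Preiss
\cite{KP}, so that $n=3$ and $d=4$. The function
\[
u(x)=\frac{(|x'|^2-x_4^2)_+}{|x'|}
\]
is Lipschitz, and $\Delta u=2\sqrt2\,\mu$. So, for a suitable $b$, the function \eqref{e:V} is a
multiple of $u$ on $\R^4$. It is constant on the cone, which is a cycle and is not flat. But it
is also constant on one side of the cone, and \eqref{e:S} fails.

\section{Proof of Lemma~\ref{l:local}}\label{s:local}

By Lemma~\ref{l:plane}, it is enough to show that $\mu$ is supported in an $n$-plane. Assume
that it is not, so that $E(r)>0$ for all large $r$. Implied constants in this section may
depend on the lower limit in \eqref{e:mass}.

\subsection{Choice of Scales}

Let $F(r)=E(r)^2/r$, and note that $F(r)\le2^{n+3}F(2r)$. By \eqref{e:E}, there are
$\epsilon_j\to0$ and $R_j\to\infty$ with $F\le\epsilon_j/R_j$ on $[R_j,\infty)$. For large $j$,
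let $r_j$ be the largest power of two with $F(r_j)>\epsilon_j/R_j$. Then $r_j<R_j$ and
$r_j\to\infty$. With $\delta_j=E(r_j)$,
\[
0<\delta_j^2\le2^{n+3}\epsilon_j,\qquad E(2^ir_j)^2\le2^i\delta_j^2,\quad i\ge0 .
\]
Set $\mu_j=r_j^{-n}\mu(r_j\,\cdot)$. By \eqref{e:mass}, $\mu_j(B_r)\gtrsim r^n$ whenever
$rr_j$ is large.

We check that one plane serves at all these scales. Fix $j$, and let $L^i$ be a best plane for
$\mu_j$ in $B_{2^i}$. By Chebyshev's inequality, half of the mass of that ball is within
$C2^{3i/2}\delta_j$ of both $L^i$ and $L^{i+1}$. By \eqref{e:growth}, the part of the ball within
$\gamma2^i$ of any $(n-1)$-plane has mass $O(\gamma2^{in})$. So, for a fixed small $\gamma$, this
half contains $n+1$ points, each at distance at least $\gamma2^i$ from the affine span of its
predecessors. It follows that
\[
\dist(y,L^i)\le\dist(y,L^{i+1})+C2^{i/2}\delta_j(2^i+|y|).
\]
(If $2^{i/2}\delta_j$ is not small this is trivial, since $L^i$ meets $B_{2^i}$.) Summing in $i$,
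\[
\int_{B_r}\dist(y,L^0)^2\,\mu_j(dy)\lesssim\delta_j^2r^{n+3},\qquad r\ge1 .
\]

Along a subsequence, the planes $L^0$ converge to a plane $L$, and $\mu_j$ converges to a
measure $\nu$ on $L$ with $0\in\supp\nu$. By Lemmas~\ref{l:limit} and \ref{l:plane},
$\nu=\theta\Hn|_L$ with $\theta>0$. Use coordinates $y=(y',y'')\in\R^n\times\R^{d-n}$ in which
$L=\{y''=0\}$. Move $\mu_j$ by an isometry, tending to the identity, that takes $L^0$ to $L$.
Then
\begin{gather}
\int_{B_r}|y''|^2\,\mu_j(dy)\lesssim\delta_j^2r^{n+3},\qquad r\ge1,\label{e:upper}\\
\int_{B_2}\dist(y,L')^2\,\mu_j(dy)\ge\delta_j^2\qquad\text{for every $n$-plane $L'$}.\label{e:lower}
\end{gather}
Parts (2) and (3) of Lemma~\ref{l:limit} show that for each $r$,
\begin{equation}\label{e:thin}
\sup\{|y''|:y\in B_r\cap\supp\mu_j\}\to0 .
\end{equation}

\subsection{The Linearized Equation}

Let $h_j$ be one coordinate of $y''/\delta_j$, and set
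\[
\mathcal E_j^R(g,\psi)=\frac12\iint_{B_R\times B_R}
\frac{(g(x)-g(y))(\psi(x)-\psi(y))}{|x-y|^{n+1}}\,\mu_j(dx)\mu_j(dy).
\]
Let $R\ge1$, and let $\psi$ be Lipschitz, supported in $B_R$, with $\int\psi\,d\mu_j=0$. In
\eqref{e:I} we can replace $K_1(-y)$ by $K(-y)$. The corresponding coordinate of $I_0(\psi)=0$,
divided by $\delta_j$, is
\begin{gather}
\mathcal E_j^{2R}(h_j,\psi)=-\int\psi\,G_j\,d\mu_j,\label{e:eq}\\
G_j(x)=\int_{B_{2R}^c}\Bigl[\frac{h_j(x)-h_j(y)}{|x-y|^{n+1}}+\frac{h_j(y)}{|y|^{n+1}}\Bigr]\mu_j(dy).\notag
\end{gather}
By \eqref{e:upper}, $\int_{B_r}|h_j|\,d\mu_j\lesssim r^{n+3/2}$, and so
\begin{equation}\label{e:G}
|G_j(x)|\lesssim R^{-1}|h_j(x)|+R^{-1/2}|x|,\qquad x\in B_R.
\end{equation}

Let $\zeta$ be a smooth bump, supported in $B_R$ and equal to one on $B_{R/2}$. Let $g$ be
$h_j$ minus its mean with respect to $\zeta^2\mu_j$. That mean is bounded in $j$. Expanding the
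square,
\begin{multline*}
\mathcal E_j^{2R}(\zeta g,\zeta g)=\mathcal E_j^{2R}(h_j,\zeta^2g)\\
+\frac12\iint_{B_{2R}\times B_{2R}}g(x)g(y)\frac{(\zeta(x)-\zeta(y))^2}{|x-y|^{n+1}}\,\mu_j(dx)\mu_j(dy).
\end{multline*}
In view of \eqref{e:upper}, the first term is bounded by \eqref{e:eq} and \eqref{e:G}, and the
second by Schur's test. Since $R$ is arbitrary,
\begin{equation}\label{e:cacc}
\sup_j\mathcal E_j^R(h_j,h_j)<\infty\qquad\text{for every $R$}.
\end{equation}

Along a further subsequence, $h_j\mu_j$ converges weakly to $h\nu$, where $h$ is a function on
$L=\R^n$ with $\int_{B_r}h^2\,d\nu\lesssim r^{n+3}$ for $r\ge1$. We claim that $h$ is affine.

Take $\varphi\in C_c^\infty(\R^n)$ of integral zero, and extend it to a function in
$C^\infty_c(\R^d)$. It acquires $\mu_j$-mean zero after we subtract $o(1)$ times a fixed bump.
Thus \eqref{e:eq}, \eqref{e:G} and \eqref{e:cacc} give, for large $R$,
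\[
\limsup_j|\mathcal E_j^{2R}(h_j,\varphi)|\le C_\varphi R^{-1/2}.
\]
The pairs with $|x-y|\le\ell$ contribute at most $C_{R,\varphi}\ell^{1/2}$ to this form, by
Cauchy--Schwarz and \eqref{e:cacc}. The others contribute
\[
\iint_{\substack{B_{2R}\times B_{2R}\\|x-y|>\ell}}h_j(x)\,\frac{\varphi(x)-\varphi(y)}{|x-y|^{n+1}}\,\mu_j(dx)\mu_j(dy).
\]
Here we can pass to the limit in $j$, because $h_j$ is locally bounded in $L^2(\mu_j)$, and the
kernel is bounded and continuous off a $\nu\times\nu$-null set. Let $\ell\to0$, and then
$R\to\infty$. We get
\[
\int_{\R^n}h\,(-\Delta)^{1/2}\varphi\,dx=0 .
\]
The integral converges absolutely, since $|(-\Delta)^{1/2}\varphi(x)|\le C(1+|x|)^{-n-2}$ for
$\varphi$ of integral zero. Here $C$ is a Schwartz seminorm of $\varphi$, so the identity
extends to Schwartz functions of integral zero. Then $\hat h$ is supported at the origin, and
$h$ is a polynomial. Its growth forces its degree to be at most one.

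\subsection{The Contradiction}

Partition $L$ into cubes $Q$ of a small side length $\ell$, keep those that meet $B_2$, and put
$\hat Q=Q\times\{|y''|<\ell\}$. By \eqref{e:thin}, these boxes cover $B_2\cap\supp\mu_j$ for
large $j$. We have $\mu_j(\hat Q)\to\theta\ell^n$, and the $\mu_j$-average $[h_j]_{\hat Q}$ tends
to the average of $h$ on $Q$. For large $j$,
\begin{align*}
\sum_Q\int_{\hat Q}|h_j-[h_j]_{\hat Q}|^2\,d\mu_j
&=\sum_Q\frac1{2\mu_j(\hat Q)}\iint_{\hat Q\times\hat Q}|h_j(x)-h_j(y)|^2\,\mu_j(dx)\mu_j(dy)\\
&\lesssim\theta^{-1}\ell\,\mathcal E^3_j(h_j,h_j).
\end{align*}
The affine function $h$ oscillates by $O(\ell)$ on each $Q$. Use \eqref{e:cacc}, and let
$j\to\infty$ and then $\ell\to0$, to see that
\[
\int_{B_2}|h_j(y)-h(y')|^2\,\mu_j(dy)\to0 .
\]
Doing this for each coordinate of $y''$, we find an affine map $H:\R^n\to\R^{d-n}$ with
\[
\int_{B_2}|y''-\delta_jH(y')|^2\,\mu_j(dy)=o(\delta_j^2).
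\]
The graph of $\delta_jH$ is an $n$-plane, so this contradicts \eqref{e:lower}.
Lemma~\ref{l:local} is proved, and with it Theorem~\ref{t:main}. \qed

\end{document}
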